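\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\w{\mathrm{w}}
\def\fa{\mathfrak{a}}\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}
\def\cH{\mathcal{H}}\def\cE{\mathcal{E}}\def\cR{\mathcal{R}}\def\cG{\mathcal{G}}
\def\ch{\mathsf{c}}\def\sh{\mathsf{s}}\def\Ch{\mathsf{C}}\def\Sh{\mathsf{S}}
\def\sL{\mathsf{L}}\def\sN{\mathsf{N}}\def\sB{\mathsf{B}}
\def\one{\mathbf{1}}
\newcommand{\app}[2]{\bigskip\begin{center}$\bullet$ $A.#1$ \textbf{#2}\end{center}}

\begin{document}
\title{Wetting transitions for the planar Ising model in long-range potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nearest-neighbour Ising model in a half-plane, at any temperature below the critical one, in a field that decays like $az^{-p}$ with the distance $z$ to the wall. For $p=3$ we prove all five critical laws that Lipowsky and Nieuwenhuizen obtained for an effective interface, including the essential singularity $\exp(-2\pi/\sqrt{2\w-1/4})$. Their parameter is $\w=am\sinh\tau$, where $m$ is the spontaneous magnetization and $\tau$ the surface tension. For $p>3$ Abraham's exponent $2$ is universal. For $1<p<3$ we obtain the first order transition, the weak fluctuation regime and the mean field regime. The main step is an exact reduction of the transfer operator, for any summable field near the wet phase, to a one-particle operator.
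\end{abstract}
\maketitle

\section{\textbf{INTRODUCTION and SUMMARY of RESULTS}}

\subsection{Physical background}$ $

Abraham \cite{A} solved the planar Ising model with a field $u$ acting on the boundary row. He found a wetting transition at which the binding free energy vanishes like $(u-u_c)^2$. Real substrates act at all distances, and a field on the inner rows destroys the exact solution. The theory of long-range wetting therefore replaces the spin system by a line of stiffness $\kappa$ in a potential, and studies
\begin{equation}\label{schr}
-\frac1{2\kappa}\frac{d^2}{dz^2}+V_{\rm eff}(z).
\end{equation}
A field decaying like $z^{-p}$ should give $V_{\rm eff}\approx z^{1-p}$. Comparison with the entropic repulsion $z^{-2}$ leads to the strong fluctuation, weak fluctuation and mean field regimes \cite{KL,LF}. A slowly decaying repulsive tail gives a first order transition \cite{PS}. In the marginal case $\kappa V_{\rm eff}\sim-\w/z^2$, Lipowsky and Nieuwenhuizen \cite{LN} found five critical laws, according to the position of $\w$ relative to $-3/8$ and $1/8$.

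Collet, Dunlop and Huillet \cite{CDH} took up the proof of these laws for a random line with steps $\pm1$. They treated $\w<-3/8$ and $-3/8<\w<1/8$ for general potentials, and the two end points in a hypergeometric example. They left open the essential singularity as $\w\searrow1/8$ and the relation with \eqref{schr}. A criterion for wetting of more general paths is given in \cite{CMT}.

Less is known for the spin system that these models are meant to describe. Building on \cite{FP}, Bissacot and Maia \cite{BM} proved that a field $az^{-p}$ with $p>1$ produces a transition. The model has been studied numerically in \cite{ABP,DMBD}. An effective diffusion was derived in \cite{IOSV} for a different problem, a layer on a wet wall in a weak uniform field. To our knowledge, no critical law of the wetting transition has been proved for the Ising model with a long-range field.

We prove the laws of all these regimes for the Ising model, at every $T<T_c$. The field is not assumed to be small or of one sign.

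\subsection{Model and summary of results}$ $

The spins $\sigma_{x,z}=\pm1$ live on $\mathbb Z\times\mathbb N$, $\mathbb N=\{1,2,\dots\}$, with nearest-neighbour coupling $K$. The temperature is absorbed in $K$ and in the field. Define $K^*$ by $\sinh2K\sinh2K^*=1$. We assume $K>K^*$, that is $T<T_c$, and put
\[
\tau=2(K-K^*),\qquad \kappa=\sinh\tau,\qquad m=(1-\sinh^{-4}2K)^{1/8}.
\]
Let $\langle\cdot\rangle^\pm$ be the plus and minus states in zero field, with free boundary at the wall. For $h=(h_z)\in\ell^1(\mathbb N)$ let
\[
\log\lambda_\pm=\lim_{n\to\infty}\frac1n\log\Big\langle\exp\sum_{x=1}^n\sum_{z\ge1}h_z\sigma_{x,z}\Big\rangle^\pm,
\qquad f(h)=\tau+\log\lambda_+-\log\lambda_- .
\]
Thus $f$ is the cost, per unit length, of inserting a thick minus layer between the wall and the plus phase. We call $h$ \emph{wet} if $f(h)=0$.

A field is \emph{of type $(p,a)$}, with $1<p\le3$, if
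\begin{equation}\label{type}
h_1=u,\qquad h_z=az^{-p}+\eta_z\quad(z\ge2),\qquad \eta_z=O(z^{-p-\zeta}),\quad\zeta>0 .
\end{equation}
The sequence $\eta$ is fixed, and $u$ and $a$ are the parameters. Powers larger than $3$ are covered by the type $(3,0)$. Put $u_c=\sup\{u:f=0\}$ and, for $p=3$,
\begin{equation}\label{defw}
\w=a\,m\sinh\tau,\qquad \nu=\sqrt{1/4-2\w}.
\end{equation}
For $p=3$ and $u_c$ finite we prove that, as $u\searrow u_c$,
\[
f\sim C\times\begin{cases}
u-u_c&\text{if }\w<-3/8,\\
(u-u_c)/|\log(u-u_c)|&\text{if }\w=-3/8,\\
(u-u_c)^{1/\nu}&\text{if }-3/8<\w<1/8,\\
\exp(-C'/(u-u_c))&\text{if }\w=1/8 .
\end{cases}
\]
Here $\sim$ means that the ratio tends to $1$. For $\w>1/8$ the wall is never wet, and for fixed $u<u_c(\w=1/8)$,
\[
f\sim C\exp\big(-2\pi/\sqrt{2\w-1/4}\big)\qquad\text{as }\w\searrow1/8 .
\]
We also show the following.

$\bullet$ Each of the five cases occurs at every $T<T_c$, and in each the parallel correlation length satisfies $\xi_\parallel\sim1/f$.

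$\bullet$ In the last three cases the rescaled magnetization profile converges to the one given by the bound state of \eqref{schr}.

$\bullet$ For $p<3$ the transition is of first order if $a<0$, and there is none if $a>0$.

$\bullet$ Removing a slowly decaying attractive tail gives the weak fluctuation and mean field laws, with explicit amplitudes.

\subsection{Open problems}$ $

We use the free fermion structure of the model in zero field. The results should hold, with $\w=am\kappa$, for other finite range ferromagnets, but our proof does not cover them. We obtain the limit of the profile and not that of the whole interface as a process. Our estimates are not uniform as $T\nearrow T_c$, so they do not describe the crossover to critical adsorption.

\subsection{Organization of the paper}$ $

Section 2 introduces the transfer operator and locates its essential spectrum. Section 3 states the reduction to one particle. Section 4 deals with solutions at zero energy and with the existence of the transition. Section 5 contains the critical laws, and Section 6 the weak fluctuation and mean field regimes. The longer proofs are collected in the Appendix, Section 7.

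\section{\textbf{FREE ENERGY and TRANSFER OPERATOR}}

\subsection{\textbf{Notation}}

The positive constants $c,C$ may change from line to line. Pairings $(\cdot,\cdot)$ are bilinear, and ${}^t$ is the transpose. On $\ell^2=\ell^2(\mathbb N)$, with basis $(e_z)$ and the convention $g(0)=0$, let $\nabla g(z)=g(z)-g(z-1)$ and $\Delta g(z)=\nabla g(z+1)-\nabla g(z)$. Define the operators $\gamma\ge\tau$, $P$ and $D$ by
\[
\cosh\gamma=\cosh\tau-\Delta/2,\qquad P=e^{\tau-\gamma},\qquad D=1-P .
\]
If $\varphi$ is analytic near $[-4,0]$, the matrix of $\varphi(\Delta)$ is $\hat\varphi(z-y)-\hat\varphi(z+y)$, with $\hat\varphi$ even and exponentially decaying. The operator $P$ is a power series in $\Delta+2$ with nonnegative coefficients, and $D=-\Delta/(2\kappa)+O(\Delta^2)$. Hence
\begin{equation}\label{walk}
0\le P_{zy}\le\hat P(z-y),\qquad\sum_n\hat P(n)=1,\qquad\sum_nn^2\hat P(n)=1/\kappa .
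\end{equation}
The difference $D^{-1}-2\kappa(-\Delta)^{-1}$ is an analytic function of $\Delta$. Hardy's inequality $(-\Delta)^{-1}\le4z^2$ therefore gives
\begin{equation}\label{hardy}
D\ge(8\kappa z^2+C)^{-1}.
\end{equation}
We shall often use the localization formula
\begin{equation}\label{ims}
(\chi g,D\chi g)=(\chi^2g,Dg)+\tfrac12\sum_{z,y}P_{zy}(\chi(z)-\chi(y))^2g(z)g(y).
\end{equation}

\subsection{\textbf{Zero field}}

Let $\mu$ be the law of the column $(\sigma_z)=(\sigma_{0,z})$ under $\langle\cdot\rangle^+$, and let $\cH=L^2(\mu)$. The plus state of a ferromagnet has the global Markov property \cite{Fo,G}: given a column, its two sides are independent. The columns thus form a reversible Markov chain, which is mixing because the state is extremal. Let $T_0$ be its transition operator.

Let $X_z$ be the flip of $\sigma_z$, made unitary on $\cH$ by the square root of the Radon--Nikodym derivative. Put $X_{[y]}=X_1\cdots X_y$ and $X_{[0]}=1$. These operators preserve positivity. They are versions of the disorder variables of \cite{KC}. The next statement is a half-plane form of the solution in \cite{SML}.

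\begin{proposition}\label{ferm}
There are fermion annihilation operators $\fa_z$, $z\ge1$, such that:

$(i)$ $\cH$ is their Fock space, with vacuum $1$, and $T_0$ is the second quantization of $e^{-\gamma}$.

$(ii)$ Both $\fa_z$ and $\fa_z^*$ have the form $\sum_{y\ge0}X_{[y]}\varphi_{zy}$, with real functions $\varphi_{zy}$ and $\|\varphi_{zy}\|_\infty\le Ce^{-c|z-y|}$.
\end{proposition}

\begin{lemma}\label{free}
$(i)$ For $b\in\ell^1$, $\|\sum_jb_j(\sigma_j-m)\|_{L^2(\mu)}\le C\|b\|_{\ell^2}$.

$(ii)$ For each $r>2$, $|(X_{[y]}\phi,X_{[y']}\phi')|\le Ce^{-c|y-y'|}\|\phi\|_r\|\phi'\|_r$.
\end{lemma}

Both are proved in Appendix $A.1$.

\subsection{\textbf{Summable fields}}

Since $h\in\ell^1$, the function $V=\sum_zh_z\sigma_z$ is bounded. Put
\[
T_\pm=e^{\pm V/2}\,T_0\,e^{\pm V/2},\qquad S=e^\tau T_+/\lambda_- .
\]
By spin flip symmetry, the expectation defining $\lambda_\pm$ is $(e^{\pm V/2},T_\pm^{n-1}e^{\pm V/2})$. The operators $T_\pm$ preserve positivity and bounded functions are dense. So the limit exists, and
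\[
\lambda_\pm=\|T_\pm\|,\qquad\|S\|=e^f,\qquad |f(h)-f(h')|\le2\|h-h'\|_{\ell^1},\qquad f(0)=\tau .
\]
They are also irreducible. By the Perron--Frobenius theorem, if $\lambda_\pm$ is an eigenvalue, it is simple and has a strictly positive eigenfunction.

\begin{theorem}\label{hvz}
Let $h\in\ell^1$ be real.

$(i)$ The essential spectrum of $T_\pm$ is contained in $[0,e^{-\tau}\lambda_\mp]$.

$(ii)$ If $f<2\tau$, then $1$ belongs to the essential spectrum of $S$. In particular $f\ge0$ for every $h$.
\end{theorem}

\textbf{Proof:} See Appendix $A.2$ for $(i)$ and Appendix $A.3$ for $(ii)$.

\medskip
When $f>0$, $e^f$ is thus an isolated eigenvalue of $S$, with a normalized eigenfunction $\psi$. We define $1/\xi_\parallel$ as the spectral gap of $-\log S$. We write $\langle\cdot\rangle_h$ for the limit, as $n\to\infty$, of the plus state with the field acting on the columns $|x|\le n$. Its one-column law is $\psi^2\mu$.

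\begin{lemma}\label{mono}
On each bounded set of fields there is $C$ such that, for all $j$, $f$ is nondecreasing in the directions $e_j$ and $Ce_j-e_{j+1}$.
\end{lemma}

\textbf{Proof:} Let the field act on the columns $1,\dots,n$. Let $d_{x,j}$ be the difference between the means of $\sigma_{x,j}$ in the plus and minus states. The derivative in $h_j$ of the $n$th approximation to $f$ is $n^{-1}\sum_{x=1}^nd_{x,j}$. The two states are stochastically ordered, so $d_{x,j}\ge0$. The conditional mean of $\sigma_{x,j}$ is $\tanh(h_j+K\sum\sigma)$, with the sum over its neighbours. This function remains increasing when we subtract $c\,\sigma_{x,j+1}$ for a small $c$. Hence $d_{x,j}\ge c\,d_{x,j+1}$. $\Box$

\section{\textbf{The EFFECTIVE INTERFACE OPERATOR}}

An interface at height $z$ should feel the potential $-2v(z)$, where
\[
v(z)=m\sum_{j>z}h_j .
\]
To measure the corrections, fix $\theta\in(0,1)$. A \emph{weight for $h$} is a bounded sequence $\omega$ such that, for all $y,z\ge1$,
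\[
z^{-4}\le\omega(z)\le(1+|y-z|)^4\omega(y),\qquad
\omega(z)\ge\Big(\sum_{j\ge z}|h_j|\Big)^{1-\theta}\Big(\sum_{j\ge z}|h_j|^2\Big)^{\theta/2}.
\]
Every $h\in\ell^1$ has a weight tending to zero. A matrix $M$ has \emph{size $\omega$} if $|M_{zy}|\le C\omega(z)e^{-c|z-y|}$. A \emph{remainder of size $\omega$} is a sum $M+N$, where $M$ has size $\omega$ and $\|\omega^{-1}N\omega^{-1}\|\le C$. Its quadratic form is $O(\sum\omega|g|^2)$.

\begin{theorem}\label{red}
Let $h^0\in\ell^1$ be real and wet. There are $\theta\in(0,1)$ and operators $\Lambda_h(\epsilon):\ell^2\to\cH$, defined for $(h,\epsilon)$ in a complex neighbourhood of $(h^0,0)$ in $\ell^1\times\mathbb C$, with the following properties.

$(i)$ We have
\[
F_h(\epsilon):=\Lambda^t(e^\epsilon-S)\Lambda=e^{\epsilon-2v}-P+M+N,
\]
where $S,\Lambda,M,N$ are analytic and uniformly bounded. For every weight $\omega$ for $h$, $M+N$ is a remainder of size $\omega$, with constants independent of $h$, $\epsilon$ and $\omega$.

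$(ii)$ For real $h$ and $\epsilon$, $\Lambda$ is a bijection from $\ker F_h(\epsilon)$ to $\ker(e^\epsilon-S)$, and these two operators have the same number of negative directions. In particular $f(h)\le\epsilon$ if and only if $F_h(\epsilon)\ge0$.
\end{theorem}

\textbf{Proof:} See Appendix $A.3$.

\medskip
By Cauchy's estimates, derivatives of $M+N$ along a complex disc are remainders of size $\omega$ whenever $\omega$ is a weight on the whole disc.

For fields of type $(p,a)$, $Cz^{1-p-\theta/2}$ is a weight. The remainder is thus smaller than the potential by a power of $z$. Writing $F_h=F_h(0)$, we obtain for all small $\delta>0$
\begin{equation}\label{eff}
F_h=D-\frac{2ma}{p-1}z^{1-p}+\cR,\qquad \cR\text{ a remainder of size }z^{1-p-\delta}.
\end{equation}
For $p=3$ the potential is $-\w/(\kappa z^2)$, which explains \eqref{defw}. Moreover
\begin{equation}\label{effeps}
F_h(\epsilon)=F_h+(e^\epsilon-1)e^{-2v}+\epsilon\,\cR',
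\end{equation}
with $\cR'$ of the same size as $\cR$.

\section{\textbf{ZERO MODES and PHASE TRANSITION}}

For $p=3$, a \emph{zero mode} is a sequence $g$ with $z^{-2-\delta}g\in\ell^2$ and $F_hg=0$. Since $N$ is not local, this equation is not a recursion. Uniqueness of the zero mode, and the fact that it cannot decay too fast, will come from positivity in the spin system. We put $\beta=\sqrt{2\w-1/4}$ and read $\beta^{-1}\sin(\beta l)$ as $l$ when $\beta=0$.

\begin{proposition}\label{zero}
Let $h^0$ be wet, of type $(3,a^0)$, with $\nu=\nu_0\in[0,1]$. Let $(u,a)$ vary near its value at $h^0$, with $a=a^0$ if $\nu_0>0$. The zero modes of $h$ are the multiples of a sequence $g_h$ which is analytic in the parameters, and $g_{h^0}\notin\ell^2$.

$(i)$ If $\nu_0=0$, there are analytic functions $(A,B)\ne(0,0)$ such that, uniformly,
\[
g_h(z)=\sqrt z\,\big(A\cos(\beta\log z)+B\beta^{-1}\sin(\beta\log z)+O(z^{-\delta/4})\big).
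\]

$(ii)$ If $\nu_0>0$, then $B=\lim z^{-1/2-\nu}g_h(z)$ exists and is analytic. If $B(h^0)=0$, there is a constant $A\neq0$ such that
\[
g_h(z)=(A+o(1))\,z^{1/2-\nu}+(1+o(1))\,B(h)\,z^{1/2+\nu}.
\]
The terms $o(1)$ are bounded and tend to zero as $(1/z,h)\to(0,h^0)$.
\end{proposition}

\textbf{Proof:} See Appendix $A.4$.

\medskip
The surface field $u$ enters $F_h$ only through the remainder. The next result shows that it still acts at first order.

\begin{proposition}\label{trans}
Let $h^0$ be wet, of type $(p,a)$. Let $g$ be either a real nonzero element of $\ker F_{h^0}$ in $\ell^2$, or the zero mode of Proposition \ref{zero} in a case where $B(h^0)=0$. Then
\[
d:=-(g,\partial_uF_{h^0}\,g)>0,\qquad\text{and}\qquad h^0_1=u_c .
\]
In the second case, $\partial_uB=-\kappa d/(\nu A)$ if $\nu>0$, and $\partial_uB=-2\kappa d/A$ if $\nu=0$.
\end{proposition}

\textbf{Proof:} See Appendix $A.5$.

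\medskip
Call the type \emph{subcritical} if $p=3$ and $\w<1/8$, or if $p<3$ and $a<0$. Let $\cE$ be the Hilbert space with norm $\|g\|_\cE^2=\|\nabla g\|^2+\sum z^{1-p}g^2$. Finitely supported sequences are dense in it.

\begin{proposition}\label{energy}
Let the type be subcritical. For $u<u_c$ the form of $F_h$ is coercive on $\cE$. For $u=u_c$ its kernel in $\cE$ is a line, and it is coercive on the orthogonal complement. This line lies in $\ell^2$ if $p<3$ or $\w<-3/8$. Otherwise it is spanned by the zero mode, and $B=0$.
\end{proposition}

\begin{theorem}\label{exist}
$(i)$ If $p=3$ and $\w>1/8$, or if $p<3$ and $a>0$, then $f>0$ for all $u$.

$(ii)$ If $h_z\le0$ for $z\ge2$ and $\sum_{z\ge2}|h_z|<\tau/2$, then $-K\le u_c<0$.

$(iii)$ If $0<\w\le1/8$ and $h_z=az^{-3}\one_{z>n}$ for $z\ge2$, with $n$ large, then $u_c$ is finite.
\end{theorem}

These two statements are proved in Appendices $A.6$ and $A.7$.

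\section{\textbf{CRITICAL INDICES}}

We can now state the main result.

\begin{theorem}\label{main}
Let $T<T_c$ and let $h$ be of type $(p,a)$. In $(i)$--$(iv)$ assume that $u_c$ is finite, and let $t=u-u_c\searrow0$. There are constants $C,C'>0$ such that:

$(i)$ If $p=3$ and $\w<-3/8$, or if $p<3$ and $a<0$, then $f\sim Ct$.

$(ii)$ If $p=3$ and $\w=-3/8$, then $f\sim Ct/|\log t|$.

$(iii)$ If $p=3$ and $-3/8<\w<1/8$, then $f\sim Ct^{1/\nu}$.

$(iv)$ If $p=3$ and $\w=1/8$, then $f\sim Ce^{-C'/t}$.

$(v)$ If $p=3$, $u<u_c(\w=1/8)$ is fixed and $\w\searrow1/8$, then $f\sim Ce^{-2\pi/\sqrt{2\w-1/4}}$.
\end{theorem}

\begin{theorem}\label{prof}
In all five cases $\xi_\parallel\sim1/f$. In cases $(iii)$--$(v)$ let $\xi_\perp=(2\kappa f)^{-1/2}$. Then for every $x>0$,
\[
\langle\sigma_{0,\lceil x\xi_\perp\rceil}\rangle_h\longrightarrow
m\left(2\,\frac{\int_0^xyK_{\nu}(y)^2\,dy}{\int_0^\infty yK_{\nu}(y)^2\,dy}-1\right),
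\]
where $K_\nu$ is the modified Bessel function, and $\nu=0$ in cases $(iv)$ and $(v)$.
\end{theorem}

Cases $(iii)$--$(v)$ rest on the following scaling limit, in which the zero mode supplies the boundary condition for \eqref{schr}. Threshold behaviour of short-range Schr\"odinger operators is governed by zero modes in a similar way \cite{KS}.

\begin{proposition}\label{quant}
In the setting of Proposition \ref{zero}, let $h\to h^0$ along a real sequence. Assume either $0<\nu_0<1$ and $B(h^0)=0$, or $\nu_0=0$ and $\w\ge1/8$. Let $e^\epsilon>1$ be an eigenvalue of $S$, let $g\in\ker F_h(\epsilon)$ be a real unit vector, and put $k=\sqrt{2\kappa\epsilon}$, $l=\log(1/k)$.

Up to sign, $k^{-1/2}g(\lceil x/k\rceil)$ converges in $L^2(0,\infty)$ to the normalized multiple of $\sqrt xK_{\nu_0}(x)$. Moreover, with $\gamma_E$ denoting Euler's constant,
\begin{align}
Bk^{-2\nu}/A&\to4^{-\nu}\Gamma(-\nu)/\Gamma(\nu)&&\text{if }\nu_0>0,\label{q1}\\
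\frac{A\cos\beta l+B\beta^{-1}\sin\beta l}{B\cos\beta l-A\beta\sin\beta l}&\to\gamma_E-\log2&&\text{if }\nu_0=0.\label{q2}
\end{align}
\end{proposition}

The proposition is proved in Appendix $A.8$, and the two theorems in Appendices $A.9$ and $A.10$.

\section{\textbf{WEAK FLUCTUATION and MEAN FIELD REGIMES}}

By Theorem \ref{exist}, a slowly decaying attractive tail binds the interface, however small its amplitude. Sending this amplitude to zero gives another wetting transition.

\begin{theorem}\label{weak}
Let $h^0$ be of subcritical type $(p,a)$, with $u<u_c$. Let $1<q<p$ and $h_z=h^0_z+bz^{-q}$. Put
\[
\mathcal V(x)=\frac{2m}{q-1}x^{1-q}+\frac{2ma}{p-1}x^{1-p}.
\]
Then $f(h)\sim E\,b^{(p-1)/(p-q)}$ as $b\searrow0$, where
\[
E=\begin{cases}
\max_{x>0}\mathcal V(x)&\text{if }p<3,\\[3pt]
\sup\big\{\int\mathcal VG^2-\frac1{2\kappa}\int G'^2:\ G\in H^1_0(0,\infty),\ \int G^2=1\big\}&\text{if }p=3.
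\end{cases}
\]
\end{theorem}

\textbf{Proof:} See Appendix $A.11$.

\medskip
The first line is the mean field regime and the second is the weak fluctuation regime. For example, a tail $b/z^2$ added to a short-range wet wall gives the Coulomb problem, and $f\sim2m^2b^2\sinh\tau$.

\section{\textbf{APPENDIX: PROOFS}}

\app{1}{PROOF of PROPOSITION \ref{ferm} and LEMMA \ref{free}.}

Put $\ch=\cosh K$, $\sh=\sinh K$, $\Ch=\cosh2K$, $\Sh=\sinh2K$, $\Ch^*=\Ch/\Sh=\cosh2K^*$ and $\Sh^*=1/\Sh$. Then $\Ch\Ch^*=1+\cosh\tau$.

For a finite set $A\subset\mathbb N$ let $b_A=\exp(-K\sum\sigma_z\sigma_y)$, where the sum is over the vertical edges with exactly one end in $A$. Let
\[
l_A(\sigma)=\Big\langle\exp\Big(-2K\sum_{z\in A}\sigma_{0,z}\sigma_{1,z}\Big)\,\Big|\,\sigma_{0,\cdot}=\sigma\Big\rangle^+ .
\]
We use the DLR equations and the conditional independence of the two sides. They show that the image of $\mu$ under the flip of $A$ has density $(b_Al_A)^2$. With $\sigma^z$ the column flipped at $z$, they also give
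\[
l_{\{z\}}(\sigma)\,(T_0\phi)(\sigma^z)=\big\langle e^{-2K\sigma_{0,z}\sigma_{1,z}}\phi(\sigma_{1,\cdot})\,\big|\,\sigma_{0,\cdot}=\sigma\big\rangle^+ .
\]
On the algebra generated by the $\sigma_z$ and $X_z$, let $\alpha_1$ and $\alpha_2$ be the conjugations by $\exp(K^*\sum X_z)$ and $\exp(\frac K2\sum\sigma_z\sigma_{z+1})$. Each involves only finitely many terms when applied to a given element. Since $\alpha_2(X_z)=b_{\{z\}}^{-1}X_z$, the last identity reads
\[
\alpha_2(X_z)T_0=\Ch\,T_0-\Sh\,\sigma_zT_0\sigma_z .
\]
The right side is symmetric, so $\alpha_2(X_z)T_0=T_0\,\alpha_2^{-1}(X_z)$. Solving for $T_0\sigma_z$ gives $T_0\sigma_z=\alpha_2\alpha_1(\sigma_z)T_0$. With $\alpha=\alpha_2\alpha_1\alpha_2$, the relation
\begin{equation}\label{auto}
T_0\,O=\alpha(O)\,T_0
\end{equation}
thus holds for a set of generators, and hence for all $O$ in the algebra.

Let $\fp_z=X_{[z-1]}\sigma_z$ and $\fq_z=\fp_zX_z$. These operators anticommute, and $\fp_z^*=\fp_z$, $\fq_z^*=-\fq_z$, $\fp_z^2=1=-\fq_z^2$. Also $X_z=\fp_z\fq_z$ and $\sigma_z\sigma_{z+1}=\fq_z\fp_{z+1}$. It follows that $\alpha_2\fp_1=\fp_1$ and
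\begin{equation}\label{rules}
\begin{aligned}
\alpha_1\fp_z&=\Ch^*\fp_z-\Sh^*\fq_z,&\qquad\alpha_1\fq_z&=\Ch^*\fq_z-\Sh^*\fp_z,\\
\alpha_2\fq_z&=\ch\,\fq_z+\sh\,\fp_{z+1},&\alpha_2\fp_{z+1}&=\ch\,\fp_{z+1}+\sh\,\fq_z .
\end{aligned}
\end{equation}
Write $\fp(g)=\sum g(z)\fp_z$ for $g\in\ell^2$, and similarly for $\fq$. Then \eqref{rules} gives
\[
\alpha^{\pm1}\fq(g)=\fq(\cosh\gamma\,g)\pm\fp(\sB g),\qquad
\sB e_z=\Ch e_{z+1}-\ch^2\Sh^*e_z-\sh^2\Sh^*e_{z+2},
\]
where $\ch^2$ is replaced by $\ch$ for $z=1$. Since $\alpha$ preserves anticommutators, $\sB^t\sB=\sinh^2\gamma$. So $U=\sB(\sinh\gamma)^{-1}$ is an isometry, and $|U_{zy}|\le Ce^{-c|z-y|}$. The operators
\[
\fa(g)=\tfrac12\big(\fp(Ug)+\fq(g)\big),\qquad\fa^*(g)=\tfrac12\big(\fp(Ug)-\fq(g)\big)
\]
satisfy the canonical anticommutation relations, and $\fa_z=\fa(e_z)$ satisfies $(ii)$.

By \eqref{auto}, $T_0\fa^*(g)=\fa^*(e^{-\gamma}g)T_0$. Taking adjoints, $\fa(g)1=T_0^n\fa(e^{-n\gamma}g)1$, which tends to zero. So $1$ is a vacuum.

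The recursion $\sB^tg=0$ has characteristic roots $e^{-\tau}$ and $e^{2K+2K^*}$. Its solutions in $\ell^2$ are therefore the multiples of one unit vector $g_*$. The linear combination $\alpha\fp(g_*)$ anticommutes with all $\fa_z$ and $\fa_z^*$, so it equals $\pm\fp(g_*)$. By \eqref{auto} and mixing, $\fp(g_*)1$ is constant. The Fock space built on $1$ is then invariant under all $\fp_z$ and $\fq_z$. It contains the local functions, so it is $\cH$. This proves Proposition \ref{ferm}.

\medskip
\textbf{- Proof of Lemma \ref{free}$(i)$.} By Proposition \ref{ferm}$(ii)$, $\fa_y$ commutes or anticommutes with $\sigma_j$ up to $O(e^{-c|y-j|})$. Hence $\|\fa_y\sigma_j1\|\le Ce^{-c|y-j|}$. Since $\operatorname{Var}\phi\le\sum_y\|\fa_y\phi\|^2$, the variance of $\sum b_j\sigma_j$ is at most $C\|b\|_{\ell^2}^2$. It remains to show that $\langle\sigma_z\rangle^+=m+O(e^{-cz})$.

Up to exponentially small errors, $\sigma_z1$ has no fermion above $3z/2$, and $\sigma_{2z}1$ has none at or below $3z/2$. So the covariance of $\sigma_z$ and $\sigma_{2z}$ is $O(e^{-cz})$. Wick's rule, applied to $\prod_j\fq_j\fp_{j+1}$, gives
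\[
\langle\sigma_z\sigma_{2z}\rangle^+=\det(U_{j+1,i})_{z\le i,j<2z}.
\]
Up to $O(e^{-cz})$, this is the Toeplitz matrix whose symbol is the phase of
\[
(1-e^{-\tau}e^{-ik})(1-e^{-2K-2K^*}e^{ik}).
\]
Both matrices are contractions, so their determinants differ by $O(e^{-cz})$. The Toeplitz determinant is the correlation at distance $z$ along an axis of the full plane \cite{MPW}, which is at least $m^2$. Thus $\langle\sigma_z\rangle^+\langle\sigma_{2z}\rangle^+\ge m^2-Ce^{-cz}$. Both factors lie in $[0,m]$ by Griffiths' inequalities, and the claim follows.

\medskip
\textbf{- Proof of Lemma \ref{free}$(ii)$.} Let $y<y'$ and $A=(y,y']$. The operator $X_{[y]}X_{[y']}$ preserves positivity, so its norm from $L^\infty$ to $L^1$ is $\int b_Al_A\,d\mu\le e^{2K}\int l_A\,d\mu$. By Kramers--Wannier duality, $\int l_A\,d\mu$ is the correlation of two dual spins at heights $y+\frac12$ and $y'+\frac12$. The dual model has coupling $K^*$ and plus spins at height $\frac12$.

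By Griffiths' inequalities, this correlation is at most the magnetization at the centre of a plus box of radius $y'-y-1$. Since $K^*$ is subcritical, that is $O(e^{-c(y'-y)})$ \cite{DRT}. The operator is also unitary on $L^2$, and Riesz--Thorin interpolation completes the proof. $\Box$

\app{2}{PROOF of THEOREM \ref{hvz}$(i)$.}

We annihilate a fermion far from the wall. Arguments of this kind are standard for the HVZ theorem in field theory, see \cite{DG}. Here the operation also exchanges $T_+$ and $T_-$, because it flips the spins near the wall.

Let $V_y=\sum_{j>y}h_j\sigma_j$. Then
\begin{equation}\label{flip}
e^{\pm V/2}X_{[y]}e^{\pm V/2}=X_{[y]}e^{\pm V_y}.
\end{equation}
By Proposition \ref{ferm}$(ii)$, $\fa_ze^{V/2}-e^{-V/2}e^{V_z}\fa_z$ has norm at most $C\sum_je^{-c|j-z|}|h_j|$. This bound is square summable in $z$. Also $\|V_z\|_\infty\to0$.

Put $\fa\phi=(\fa_z\phi)_z\in\ell^2\otimes\cH$. Call an operator $O$ \emph{negligible} if it is bounded from the domain of $\fa$, with its graph norm, to $\ell^2\otimes\cH$, and if $\|\one_{z>n}O\|\to0$. We have shown that $\fa e^{V/2}-(1\otimes e^{-V/2})\fa$ is negligible. The operator $\fa T_0=(e^{-\gamma}\otimes T_0)\fa$ is bounded on $\cH$. Hence $\fa T_+$ is bounded on $\cH$, and $\fa T_+-(e^{-\gamma}\otimes T_-)\fa$ is negligible.

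Let $\lambda>0$ and let $(\psi_i)$ be a Weyl sequence: $\|\psi_i\|\to1$, $\psi_i\rightharpoonup0$ and $(T_+-\lambda)\psi_i\to0$. Replacing $\psi_i$ by $T_+\psi_i/\lambda$, we may assume that $\fa\psi_i$ is bounded and that $\fa(T_+-\lambda)\psi_i\to0$. Let $\chi$ increase linearly from $0$ at $z=n$ to $1$ at $z=2n$, and put $\Phi_i=\chi\fa\psi_i$. Since $\|[\chi,e^{-\gamma}]\|\le C/n$,
\[
\lim_{n\to\infty}\limsup_i\|(e^{-\gamma}\otimes T_--\lambda)\Phi_i\|=0 .
\]
The states with no fermion above $2n$ form a finite-dimensional space, so $\liminf_i\|\Phi_i\|\ge1$. Thus $\lambda$ is in the spectrum of $e^{-\gamma}\otimes T_-$, and $\lambda\le e^{-\tau}\lambda_-$. Changing $h$ to $-h$ gives the statement for $T_-$. $\Box$

\medskip
The proof gives one more fact. Suppose that $\lambda_-$ is an isolated eigenvalue, with normalized eigenfunction $\Omega$, and that $\lambda=e^{-\tau}\lambda_-$. Then the component of $\Phi_i$ orthogonal to $\ell^2\otimes\Omega$ vanishes in the same double limit. Therefore
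\begin{equation}\label{weyl}
\liminf_i\sum_{z>n}|(\fa_z^*\Omega,\psi_i)|^2\ge1/2\qquad\text{for all large }n .
\end{equation}

\app{3}{PROOF of THEOREM \ref{hvz}$(ii)$ and THEOREM \ref{red}.}

In Steps 1--3 we assume only that $f(h^0)<2\tau$.

\textbf{Step 1: the state of the wall.} By Theorem \ref{hvz}$(i)$, $\lambda_-$ is a simple isolated eigenvalue of $T_-$. It extends analytically to a complex ball around $h^0$. So does its eigenfunction $\Omega$, normalized by $(\Omega,\Omega)=1$, and $|(\Omega,1)|\ge c$ on the ball.

The functions $\lambda_-^{-n}T_-^n1$ converge to $(\Omega,1)\Omega$. Their increments are $O(e^{-cn})$ in $L^2$ and $O(e^{Cn})$ in $L^\infty$, hence summable in $L^{r_1}$ for some $r_1>2$. Thus $\|\Omega\|_{r_1}\le C$. We fix $r\in(2,r_1)$ and define $\theta$ by $1/r=1/r_1+\theta/2$.

\textbf{Step 2: sizes.} Say that a map $Y:\ell^2\to\cH$ has \emph{size $\omega$} if
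\[
Ye_z=\sum_{y\ge0}X_{[y]}\phi_{zy},\qquad\|\phi_{zy}\|_r\le C\omega(z)e^{-c|z-y|}.
\]
We write $O(\omega)$ for maps and for matrices of size $\omega$, and we allow $\omega\equiv1$. Sizes multiply when a map or a matrix is composed with a matrix. By Lemma \ref{free}$(ii)$,
\begin{equation}\label{gram}
Y=O(\omega),\quad Y'=O(\omega')\quad\Longrightarrow\quad Y^tY'=O(\omega\omega'),\qquad\|Y\omega^{-1}\|\le C .
\end{equation}

\textbf{Step 3: adding an interface.} Define maps of size $1$ by
\[
J^0g=\fa^*(g)\Omega,\qquad J^\pm g=e^{\pm V/2}\fa^*(g)e^{\pm V/2}\Omega .
\]
From $T_0\fa^*(g)=\fa^*(e^{-\gamma}g)T_0$ and $T_-\Omega=\lambda_-\Omega$ we get the exact identity
\begin{equation}\label{exact}
SJ^-=J^+P .
\end{equation}
By \eqref{flip}, $J^\pm e_z=\sum_yX_{[y]}\varphi_{zy}e^{\pm V_y}\Omega$. Lemma \ref{free}$(i)$ and interpolation between $L^2$ and $L^\infty$ give $\|V_y-v(y)\|_{2/\theta}\le C\omega(y+1)$. Also $|h_j|\le\omega(j)$. By H\"older's inequality,
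\[
\|(e^{\pm V_y}-e^{\pm v(z)})\Omega\|_r\le C(1+|y-z|)^5\omega(z).
\]
Hence $J^\pm=J^0e^{\pm v}+O(\omega)$. Put $J=J^-e^v$ and $\sL=e^vPe^v$. Then \eqref{exact} becomes
\begin{equation}\label{inter}
SJ=J\sL+O(\omega),\qquad J=J^0+O(\omega).
\end{equation}
At $h^0$ take a weight tending to zero. We have
\[
(\fa_z^*\Omega,\fa_y^*\Omega)=\one_{z=y}-(\fa_y\Omega,\fa_z\Omega),
\]
and $\fa_z\to0$ strongly. So the entries of $J^tJ-1$, which are $O(e^{-c|z-y|})$, tend to zero at infinity. Applying $J$ to slowly varying unit vectors that escape to infinity gives a Weyl sequence for $S$ at $1$. This proves Theorem \ref{hvz}$(ii)$.

\textbf{Step 4: orthonormalization.} Fix a large $n_0$ and let $\Sigma e_z=e_{z+n_0}$. Define $J'$ by $J'e_1=1$, the constant function, and $J'e_z=J\Sigma e_z$ for $z\ge2$.

The entries of $P\Sigma-\Sigma P$ are $O(e^{-c(z+y)})$, and $|v(z+n_0)-v(z)|\le C\omega(z)$. Hence $\sL\Sigma-\Sigma\sL=O(\omega)$. The change in the first column also contributes $O(\omega)$, because $S1$ is bounded and $\omega\ge z^{-4}$. Thus $SJ'=J'\sL+O(\omega)$.

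Let $\cG=J'^tJ'$. Lemma \ref{free}$(ii)$ gives $(1,Je_z)=O(e^{-cz})$. Together with Step 3 this shows that, at $h^0$ and for $n_0$ large,
\[
\sup_z\sum_ye^{c|z-y|}|(\cG-1)_{zy}|<1/2 .
\]
By Cauchy's estimates this persists on a smaller ball. The norm on the left is submultiplicative, so the binomial series defines $\cG^{-1/2}=O(1)$.

The matrices $\sL$ and $J'^tSJ'=\cG\sL+O(\omega)$ are symmetric, so $[\cG,\sL]=O(\omega)$. Summing the series term by term gives $[\cG^{-1/2},\sL]=O(\omega)$. The map $I=J'\cG^{-1/2}$ therefore has size $1$ and satisfies
\[
I^tI=1,\qquad SI=I\sL+R,\qquad R=O(\omega).
\]

\textbf{Step 5: a gap on the complement.} Let $Q=1-II^t$, and now assume that $h^0$ is wet, so that $0\le S\le1$ at $h^0$. We claim that $\|QSQ\|<1$ there.

Otherwise there are unit vectors $\psi_i=Q\psi_i$ with $(S-1)\psi_i\to0$. Any weak limit is fixed by $S$ and orthogonal to $1$, so it vanishes by the Perron--Frobenius theorem. Thus $(\psi_i)$ is a Weyl sequence. But $(Je_z,\psi_i)=0$ for $z\ge n_0+2$, and $\|(J-J^0)\one_{z>n}\|\to0$. This contradicts \eqref{weyl}.

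\textbf{Step 6: the Schur complement.} We apply the Feshbach map, as in \cite{BFS}. By Step 5, $W=Q(e^\epsilon-QSQ)^{-1}Q$ is analytic and bounded near $(h^0,0)$. Put
\[
\Lambda=(I+WR)e^{-v},\qquad M=-e^{-v}I^tRe^{-v},\qquad N=-e^{-v}R^tWRe^{-v}.
\]
Computing the components along $Q$ and $II^t$ gives
\begin{equation}\label{lift}
(e^\epsilon-S)\Lambda=Ie^v\,(e^{\epsilon-2v}-P+M+N),\qquad I^t\Lambda=e^{-v}.
\end{equation}
With \eqref{gram}, this proves $(i)$. The ranges of $\Lambda$ and $Q$ are complementary, and they are orthogonal for the form of $e^\epsilon-S$. For real parameters this form is coercive on the range of $Q$. This proves $(ii)$. $\Box$

\medskip
Note for later use that, at $(h^0,0)$, the operators $\Lambda-I$ and $I-J^0\Sigma$ are compact.

\app{4}{PROOF of PROPOSITION \ref{zero}.}

Write $F=F_h$ and $s=2+\delta$, and take $\delta<\nu_0$ if $\nu_0>0$. Let $\Xi=-\Delta D^{-1}=2\kappa+\Xi_1D$. The operators $\Xi^{\pm1}$ and $\Xi_1$ are analytic functions of $\Delta$. By \eqref{eff},
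\begin{equation}\label{xi}
\Xi F=-\Delta-2\w z^{-2}-\frac\w\kappa\,\Xi_1\big(z^{-2}D+[D,z^{-2}]\big)+\Xi\cR,
\end{equation}
and $[D,z^{-2}]$ has size $z^{-3}$.

\textbf{Step 1: asymptotics.} Let $z^{-s}g\in\ell^2$, with $Fg$ finitely supported. The estimates below are uniform over zero modes with $\|z^{-s}g\|\le1$, also for complex parameters. Inserting $Dg=Fg+\frac\w\kappa z^{-2}g-\cR g$ in \eqref{xi} gives
\[
\Delta g+2\w z^{-2}g=M'g+\rho,\qquad M'\text{ of size }z^{-s},\qquad\|z^s\rho\|\le C .
\]
The vector $Z=(z^{-1/2}g,\ z^{1/2}\nabla g-\frac12z^{-1/2}g)$ then satisfies
\begin{equation}\label{sys}
Z(z+1)=(1+1/z)^{\sN}Z(z)+E(z),\qquad\sN=\begin{pmatrix}0&1\\\nu^2&0\end{pmatrix},
\end{equation}
with $|E|\le C(z^{-2}|Z|+z^{1/2}|M'g+\rho|)$. If $|Z|\le\Psi$, where $\Psi$ is a sum of two power functions, it follows that
\begin{equation}\label{dyad}
\sum_{n\le z<2n}|E(z)|\le Cn^{-\delta}\big(\Psi(n)+n^{-1}\big).
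\end{equation}
Initially $|Z|\le Cz^3$. Summing \eqref{sys} from $z=1$ and using \eqref{dyad} repeatedly, we reach $|Z|\le Cz^{\nu'}$ for any fixed $\nu'>|\operatorname{Re}\nu|$.

Let $\nu_0=0$, and restrict the parameters so that $|\nu|<\delta/8$. Take $\nu'=\delta/4$. Then $z^{-\sN}Z(z)$ converges to a limit $(A,B)$ with error $O(z^{-\delta/2})$, and
\begin{equation}\label{as0}
Z(z)=z^{\sN}(A,B)+O(z^{-\delta/4}).
\end{equation}

Let $\nu=\nu_0>0$ and write $Z=Z_+\cdot(1,\nu)+Z_-\cdot(1,-\nu)$. The choice $\nu'=\nu+\delta/2$ shows that $B=\lim z^{-\nu}Z_+$ exists. Suppose that $|Z|\le C(|B|z^\nu+z^\lambda)$, with $-\nu\le\lambda\le\nu'$. Sum the equation for $Z_+$ from infinity and the equation for $Z_-$ from $1$. This gives the same bound with $\max(\lambda-\delta/2,-\nu)$ in place of $\lambda$. We may therefore take $\lambda=-\nu$, and then, for $n\le z$,
\begin{equation}\label{as1}
\begin{aligned}
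Z_+(z)&=Bz^\nu+O(|B|z^{\nu-\delta}+z^{-\nu-\delta}),\\
z^\nu Z_-(z)&=n^\nu Z_-(n)+O(|B|z^{2\nu-\delta}+n^{-\delta}).
\end{aligned}
\end{equation}
If $B=0$, we define $A=\lim z^\nu Z_-$.

In both cases, if $h=h^0$ and $A=B=0$, we can sum all of \eqref{sys} from infinity. Iterating \eqref{dyad} gives $|Z|\le Cz^{-1-\delta}$, so $g\in\ell^2$.

\textbf{Step 2: cutoffs.} Keep $a=a^0$. Let $\chi_n(z)=\chi(z/n)$, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. We have
\[
[D,\chi_n]g(z)=\sum_yP_{zy}(\chi_n(z)-\chi_n(y))g(y).
\]
Since $\hat P$ is even, this is $O(n^{-3/2}\sup_{n/3\le y\le4n}|Z(y)|)$ for $n/2\le z\le3n$, up to exponentially small terms. Elsewhere it is exponentially small. As $\nu\le1$, it is bounded in $\ell^2$. Also $[\cR,\chi_n]g\to0$ in $\ell^2$. Hence
\begin{equation}\label{cut}
F\chi_ng\rightharpoonup Fg\quad\text{weakly in }\ell^2 .
\end{equation}

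Let $g_1$ be a zero mode of $h^0$ with coefficients $A_1$ and $B_1=0$. Let $g_2$ be a zero mode of $h$ with coefficient $B_2$. Put $\mathcal W=2\nu A_1B_2$ if $\nu>0$, and $\mathcal W=A_1B_2$ if $\nu=0$. By Step 1, $g_1(y)\nabla g_2(j)-g_2(y)\nabla g_1(j)\to\mathcal W$ as $y\to\infty$ with $|j-y|\le\log^2y$. So \eqref{walk} gives
\begin{align*}
([D,\chi_n]g_1,g_2)&=\tfrac12\sum_{z,y} P_{zy}(\chi_n(z)-\chi_n(y))\big(g_2(z)g_1(y)-g_1(z)g_2(y)\big)\\
&\longrightarrow-\mathcal W/(2\kappa).
\end{align*}
By dominated convergence, $([\cR,\chi_n]g_1,g_2)\to0$. On the other hand $(F_{h^0}\chi_ng_1,g_2)=(\chi_ng_1,(F_{h^0}-F_h)g_2)$. We obtain Green's identity
\begin{equation}\label{green}
\mathcal W=2\kappa\,\big(g_1,(F_h-F_{h^0})g_2\big).
\end{equation}

\textbf{Step 3: the index.} Let $\delta'=0$ if $\nu_0<1$, and $\delta'=\delta$ if $\nu_0=1$. Let $\mathcal X$ and $\mathcal Y$ be the sequence spaces with norms
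\[
\|z^{-2-\delta'}g\|+\|z^{-\delta'}\Delta g\|\qquad\text{and}\qquad\|z^{-\delta'}\rho\| .
\]
By Step 1, all zero modes lie in $\mathcal X$. By \eqref{sys}, the initial value problem for $-\Delta-2\w z^{-2}$ has a kernel bounded by $C\sqrt{zy}\,(z/y)^{\nu'}\one_{y<z}$, where we may take $\nu'<1+\delta'$. Schur's test shows that this kernel is bounded from $\mathcal Y$ to $\mathcal X$. So $-\Delta-2\w z^{-2}$ maps $\mathcal X$ onto $\mathcal Y$ and has a one-dimensional kernel. The other terms of \eqref{xi} gain a factor $z^{-\delta}$ and are compact. Thus $F:\mathcal X\to\mathcal Y$ is a Fredholm operator of index $1$.

\textbf{Step 4: no zero mode in $\ell^2$.} Let $h=h^0$, and suppose that $g_1\ne0$ is a real zero mode in $\ell^2$. If $Fg=e_z$ for some $g\in\mathcal X$, then \eqref{cut} gives $g_1(z)=\lim(g_1,F\chi_ng)=0$. So $F$ is not onto, and its kernel has dimension at least $2$. We get a contradiction by showing that every real zero mode $g$ is a multiple of $g_1$.

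The function $\psi=\Lambda g_1$ is fixed by $S$, and we may assume $\psi>0$. By Lemma \ref{free}$(ii)$, $\|Ie_z\|_q$ decays exponentially in $z$ for each $q\in[1,2)$. Also $Rz^s$ is bounded. Hence $\phi_n=\Lambda\chi_ng$ converges, in each of these spaces $L^q$, to a function $\phi$. Subtracting a multiple of $g_1$ from $g$, we arrange that $\int\phi\,d\mu=0$.

By \eqref{lift} and \eqref{cut}, $(1-S)\phi_n$ is bounded in $L^2$ and tends to zero in $L^1$. So $S\phi=\phi$, and
\[
0\le\big(\psi,S|\phi_n|-|S\phi_n|\big)=\big(\psi,|\phi_n|-|S\phi_n|\big)\le\big(\psi,|(1-S)\phi_n|\big)\to0 .
\]
Fatou's lemma gives $S|\phi|=|\phi|$. The positive and negative parts of $\phi$ are then both fixed by $S$. By irreducibility one of them vanishes, and therefore $\phi=0$.

The norm of $X_{[y]}$ on $L^\infty$ is at most $e^{Cy}$. By interpolation, $Ie_z\in L^{q'}$ for some $q'>2$. Thus $e^{-v(z)}g(z)=\lim(Ie_z,\phi_n)=0$ for all $z$, as required.

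\textbf{Step 5: conclusion.} Suppose that the kernel at $h^0$ has dimension at least $2$. It then contains some $g_1\ne0$ with $B_1=0$, and $A_1\ne0$ by Steps 1 and 4. By \eqref{green}, $B$ vanishes on the whole kernel. So some nonzero element has $A=B=0$, which contradicts Step 4.

Hence $F_{h^0}$ has a one-dimensional kernel and is onto. The same holds for nearby parameters, with an analytic kernel vector $g_h$, real for real parameters, and a uniformly bounded right inverse. The coefficients are analytic because they are uniform limits of analytic functions. Statement $(i)$ follows from \eqref{as0}. Statement $(ii)$ follows from \eqref{as1}, using continuity in $h$ at fixed $n$. $\Box$

\app{5}{PROOF of PROPOSITION \ref{trans}.}

For a finitely supported $\tilde h$ put $d(\tilde h)=-(g,\partial_{\tilde h}F_{h^0}\,g)$. If $g\in\ell^2$, let $\chi_n=1$. Otherwise $g^2\le Cz$, and we let $\chi_n(z)=(1-\log_+(z/n)/\log n)_+$. By \eqref{ims} and dominated convergence for $\cR$, $(\chi_ng,F_{h^0}\chi_ng)\to0$. Therefore
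\begin{equation}\label{var}
\lim_n(\chi_ng,F_{h^0+t\tilde h}\chi_ng)=-t\,d(\tilde h)+O(t^2).
\end{equation}
If $f$ is nondecreasing in the direction $\tilde h$, then $h^0+t\tilde h$ is wet for small $t<0$, and \eqref{var} gives $d(\tilde h)\ge0$. By Lemma \ref{mono}, $0\le d(e_{j+1})\le Cd(e_j)$. So $d=d(e_1)$ is positive unless $d(\cdot)$ vanishes identically. We exclude this with a perturbation far from the wall.

Let $g\in\ell^2$ and $\psi=\Lambda g$. Differentiating $F=\Lambda^t(1-S)\Lambda$ gives
\[
d(e_j)=(\psi,\sigma_j\psi)+\|\psi\|^2(\Omega,\sigma_j\Omega).
\]
By Lemma \ref{free}$(i)$, $\sigma_j\to m$ weakly in $L^2$, hence against every integrable function. So $d(e_j)\to2m\|\psi\|^2>0$.

In the other case take $\tilde h=n^{-1}\one_{(n,2n]}$. Then $\omega_n=Cz^{-\theta/2}(1+z/n)^{-2}$ is a weight for $h^0+t\tilde h$, for $t$ in a disc independent of $n$. The derivative of $v$ is nonnegative, and it equals $m$ for $z\le n$. By Theorem \ref{red} and Cauchy's estimate,
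\[
d(\tilde h)\ge c\sum_{z\le n}g^2-C\sum_z\omega_ng^2 .
\]
Since $g^2\sim A^2z^{1-2\nu}$ with $0\le\nu\le1$, the second sum is negligible compared with the first. So $d(\tilde h)>0$ for large $n$.

Thus $d>0$. By \eqref{var}, $h^0+te_1$ is not wet for small $t>0$, so $h^0_1=u_c$. The formulas for $\partial_uB$ follow on dividing \eqref{green} by $u-u_c$. $\Box$

\app{6}{PROOF of PROPOSITION \ref{energy}.}

By \eqref{hardy} and \eqref{eff}, the form of $F_h$ on $\cE$ is the sum of a coercive form and a compact one. It is nonnegative for $u\le u_c$, hence coercive on the orthogonal complement of its kernel. Coercivity is stable under small changes of $u$, so the kernel is nontrivial at $u_c$.

Let $g$ belong to the kernel. If $p=3$ and $\w\ge-3/8$, then $g$ is a zero mode, and $g/z\in\ell^2$ forces $B=0$.

In the remaining cases we show that $g\in\ell^2$. Let $\chi=\min(z,n)^{(p-1)/2}$ and $x_n=\|z^{(1-p)/2}\chi g\|$. By concavity, $|\chi(z)-\chi(y)|\le|z-y|\chi(z)/z$. By \eqref{walk}, the last term of \eqref{ims} is then at most $\|\chi g/z\|^2/(2\kappa)$. Also $|(\chi^2g,Ng)|\le Cx_n$. The identity $(\chi^2g,F_hg)=0$ and \eqref{hardy} give
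\[
\sum_z\Big(\frac1{8\kappa z^2+C}-\frac1{2\kappa z^2}+\frac{2m|a|}{p-1}z^{1-p}-Cz^{1-p-\delta}\Big)\chi^2g^2\le Cx_n .
\]
If $p<3$ or $\w<-3/8$, the bracket exceeds $cz^{1-p}$ for large $z$. Hence $x_n^2\le C+Cx_n$, and letting $n\to\infty$ gives $g\in\ell^2$.

In all cases the kernel has dimension at most $1$, by Proposition \ref{zero} or by the Perron--Frobenius theorem. By Proposition \ref{trans} it is trivial for $u<u_c$. $\Box$

\app{7}{PROOF of THEOREM \ref{exist}.}

$(i)$ If $h$ were wet, we would have $F_h\ge0$. Test \eqref{eff} on $G(z/n)$, with $G\in C_c^\infty(0,\infty)$, and let $n\to\infty$. For $p<3$ the negative potential dominates. For $p=3$ we get $\int G'^2\ge2\w\int G^2/x^2$ for all $G$, which is false when $\w>1/8$.

\medskip
$(ii)$ At $u=0$ we have $f\ge\tau-2\|h\|_{\ell^1}>0$. By Lemma \ref{mono}, it remains to show that $h=-Ke_1$ is wet. This agrees with \cite{A}, and we include a short proof.

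Suppose that $f>0$. Since $f\le\tau$, both $T_+$ and $T_-$ have positive eigenfunctions, $\psi$ and $\Omega$. Put $\fq_0=-1$. The map $O\mapsto e^{V/2}Oe^{V/2}$ acts on $\fq_0,\fp_1$ by the second line of \eqref{rules} with $z=0$, and it fixes the other $\fp_z,\fq_z$. So on the linear span of these operators, $T_+O=\tilde\alpha(O)T_-$, where $\tilde\alpha$ is $\alpha$ computed with this extra rule.

It follows that the bounded sequence $g(z)=(\psi,\fq_z\Omega)$, $z\ge0$, satisfies
\begin{align*}
\big(\Ch\Ch^*-\cosh(\tau-f)\big)g(z)&=\tfrac12\big(g(z-1)+g(z+1)\big)\qquad(z\ge1),\\
\big(\Ch\Ch^*-\tfrac12e^{-\tau}-\cosh(\tau-f)\big)g(0)&=\tfrac12g(1).
\end{align*}
Here we used $\ch^2(\Ch^*-1)=e^{-\tau}/2$. The coefficients on the left exceed $1$ and $1/2$ respectively, so $\sup|g|=0$. But $g(0)=-(\psi,\Omega)\ne0$.

\medskip
$(iii)$ Again $f>0$ at $u=0$. Let $h^0=ue_1$ with $u<-K$. By $(ii)$ and Proposition \ref{energy}, $F_{h^0}=D+\cR$ is coercive on $\cE$. Since $Cz^{-4}$ is a weight, $z^2\cR z^2$ is bounded. For finitely supported $\rho$ and $g=D^{-1}\rho$,
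\[
(\rho,F_{h^0}^{-1}\rho)=(\rho,g)-(g,\cR g)+(\cR g,F_{h^0}^{-1}\cR g)\le(\rho,g)+C\|z^{-2}g\|^2 .
\]
The matrix of $D^{-1}$ is $2\kappa\min(z,y)+O(1)$. So for some integer $n_1$ the right side is at most $2\kappa\sum\min(z+n_1,y+n_1)|\rho(z)\rho(y)|$.

Fix $\delta=\theta/4$. We have $-\Delta\ge H(z):=\frac14z^{-2}+cz^{-2-\delta}$. Indeed, the operator $-\Delta-\frac14z^{-2}$ maps $\sqrt z$ to a positive sequence and $z^{1/2-\delta}$ to $-(\delta^2+o(1))z^{-3/2-\delta}$. So $\sqrt z-c'z^{1/2-\delta}$ is a positive supersolution of $-\Delta-H$, for suitable small $c'$ and $c$. Since $\min(z,y)$ is the matrix of $(-\Delta)^{-1}$, inversion yields
\[
F_{h^0}\ge H(z+n_1)/(2\kappa).
\]
Let $\tilde h=az^{-3}\one_{z>n}$ and $h=h^0+\tilde h$. For $|t|\le n^\delta$, $Cz^{-2-\delta}$ is a weight for $h^0+t\tilde h$. By Cauchy's estimate and $e^{-2v}-1\ge-2v$,
\[
F_h\ge\frac{H(z+n_1)}{2\kappa}-\frac1{8\kappa\max(z,n)^2}-Cn^{-\delta}z^{-2-\delta}.
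\]
This is nonnegative for large $n$, so $h$ is wet. $\Box$

\app{8}{PROOF of PROPOSITION \ref{quant}.}

We have $\epsilon\le f\to0$ and, by \eqref{effeps}, $\|F_hg\|\le Ck^2$. The right inverse from Appendix $A.4$, with $\delta'=0$, gives
\[
g=c_hg_h+g',\qquad\|z^{-2}g'\|+\|\Delta g'\|\le Ck^2 .
\]
Let $G(x)=k^{-1/2}g(\lceil x/k\rceil)$, and let $G=G_0+G_1$ be the corresponding decomposition. Then $\|(x+k)^{-2}G_1\|\le C$, and the rescaled second differences of $G_1$ are bounded in $L^2$. So $G_1$ is precompact in $L^2(0,X)$ for every $X$, and $G_0$ is bounded in $L^2(0,1)$.

If $\nu_0>0$, put $(A',B')=(A,Bk^{-2\nu})$. If $\nu_0=0$, put $(A',B')=e^{l\sN}(A,B)$. In the second case $|(A',B')|\ge c/l$, so the error $O(z^{-\delta/4})$ in Proposition \ref{zero} is negligible on the scale $1/k$. By that proposition, along a subsequence $G_0$ converges in every $L^2(0,X)$ to a multiple of
\begin{equation}\label{euler}
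A''x^{1/2-\nu}+B''x^{1/2+\nu}\qquad\text{or}\qquad\sqrt x\,(A''+B''\log x),
\end{equation}
respectively. Here $(A'',B'')$ is the limit of $(A',B')/|(A',B')|$.

No mass escapes to infinity. To see this, let $\chi$ increase linearly from $0$ at $z=X/k$ to $1$ at $z=2X/k$. The identity $(\chi^2g,F_h(\epsilon)g)=0$, with \eqref{ims}, \eqref{eff} and \eqref{effeps}, gives $\epsilon\|\chi g\|^2\le Ck^2/X^2$.

So along a subsequence $G$ converges in $L^2(0,\infty)$ to a unit vector $G_\infty$. Test the equation against $\varphi(kz)$, with $\varphi\in C_c^\infty(0,\infty)$. The remainders are smaller than the other terms by a factor $k^\delta$, and we get
\[
-G_\infty''+(\nu_0^2-\tfrac14)x^{-2}G_\infty=-G_\infty .
\]
Hence $G_\infty$ is a multiple of $\sqrt xK_{\nu_0}(x)$.

Near $0$, $G_\infty$ differs from a multiple of \eqref{euler} by an element of $x^2L^2$. No nonzero function of the form \eqref{euler} belongs to $x^2L^2(0,1)$. We can therefore read off $A'':B''$ from the expansions
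\begin{align*}
2K_\nu(x)&=\Gamma(\nu)(x/2)^{-\nu}+\Gamma(-\nu)(x/2)^\nu+O(x^{2-\nu}),\\
-K_0(x)&=\gamma_E-\log2+\log x+O(x^2\log x).
\end{align*}
This gives \eqref{q1} and \eqref{q2}. The limits do not depend on the subsequence. $\Box$

\app{9}{PROOF of THEOREM \ref{main}.}

In $(i)$--$(iv)$ let $h^0$ be the field with $u=u_c$. In $(i)$--$(iii)$ let $g$ span the kernel of Proposition \ref{energy}, and let $d>0$ be given by Proposition \ref{trans}.

\medskip
$(i)$ Since $g\in\ell^2$, we have $0\le(g,F_h(f)g)\le-dt+Ct^2+Cf$. So $f\ge ct$. The function $\log\lambda_+$ is convex in $u$ and $\log\lambda_-$ is analytic. Hence $f$ has a finite right derivative at $u_c$, and this derivative is positive.

\medskip
$(ii)$ Here $g\sim Az^{-1/2}$ and $\nabla g=O(z^{-3/2})$. Take $n=t^{-1/2}|\log t|$ and the cutoff $\chi_n$ of Appendix $A.4$. Then $\|(1-\chi_n)g\|_\cE^2\le Cn^{-2}=o(t)$. Therefore
\[
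0\le(\chi_ng,F_h(f)\chi_ng)=-(d+o(1))\,t+(\tfrac12A^2+o(1))\,f\,|\log t| .
\]
For the reverse bound, take $g_t\in\ker F_h(f)$ with $\|g_t\|_\cE=\|g\|_\cE$. Write $g_t=c_tg+g'$, with $c_t\ge0$ and $g'\perp g$ in $\cE$. By \eqref{effeps},
\[
(g',F_{h^0}g')+(e^f-1)\|g_t\|^2=-t\,(g_t,\partial_uF_{h^0}\,g_t)+O(t^2+f).
\]
Since $f\le2t$, coercivity gives $\|g'\|_\cE^2\le Ct$. Hence $c_t\to1$ and $\|g'\one_{z\le t^{-1/2}}\|\le C$. It follows that $\|g_t\|^2\ge(\frac12A^2+o(1))|\log t|$, while the right side above is $(d+o(1))t+O(f)$. The two bounds give $f\sim2dt/(A^2|\log t|)$.

\medskip
$(iii)$ By Proposition \ref{trans}, $B\sim-\kappa dt/(\nu A)$. Then \eqref{q1}, with $\epsilon=f$, gives
\[
(\kappa f/2)^\nu\sim\frac{\kappa d\,\Gamma(\nu)}{A^2\,\Gamma(1-\nu)}\;t .
\]

\medskip
$(iv)$ With $\beta=0$ and $\epsilon=f$, \eqref{q2} reads $l=-A/B+\gamma_E-\log2+o(1)$. Since $l\to\infty$, we must have $B(h^0)=0$. By Proposition \ref{trans} and analyticity, $-A/B$ has a simple pole at $t=0$ with positive residue $A(h^0)^2/(2\kappa d)$. The result follows from $f=e^{-2l}/(2\kappa)$.

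\medskip
$(v)$ Let $h^0$ be the field with $\w=1/8$. Since $u<u_c$, Proposition \ref{trans} shows that $B(h^0)\ne0$. The left side of \eqref{q2} equals $\beta^{-1}\tan(\beta l+\arctan(A\beta/B))$. So every eigenvalue $e^\epsilon>1$ satisfies
\begin{equation}\label{tower}
l=\frac{j\pi}\beta-\frac{A(h^0)}{B(h^0)}+\gamma_E-\log2+o(1)
\end{equation}
for some integer $j$. Since $l\to\infty$, we have $j\ge1$.

It remains to see that $j=1$ for $\epsilon=f$. Choose $\varphi\in C_c^\infty(0,5\pi/4)$ with $\int\varphi'^2<\int\varphi^2$, and let $g(z)=\sqrt z\,\varphi(\beta\log z)$. Its support lies in $z\ge e^{c/\beta}$, so \eqref{eff} gives
\[
(g,F_hg)=\frac\beta{2\kappa}\int(\varphi'^2-\varphi^2)+O(e^{-c/\beta})\le-c\beta .
\]
Also $\|g\|^2\le Ce^{5\pi/(2\beta)}$. From $F_h(f)\ge0$ we get $f\ge c\beta e^{-5\pi/(2\beta)}$, which excludes $j\ge2$. $\Box$

\app{10}{PROOF of THEOREM \ref{prof}.}

By Theorem \ref{hvz}, $1/\xi_\parallel=f-\epsilon$, where $e^\epsilon$ is the second eigenvalue of $S$ above $1$, and $\epsilon=0$ if there is none. In cases $(i)$ and $(ii)$, $F_h$ remains coercive on a hyperplane of $\cE$ for small $t$. So $\epsilon=0$.

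Consider cases $(iii)$--$(v)$. The unit vectors $g$ of Proposition \ref{quant} tend weakly to zero. By the note at the end of Appendix $A.3$,
\begin{equation}\label{onek}
\Lambda g=Ig+o(1)=J^0\Sigma g+o(1),
\end{equation}
with $I$ and $J^0$ taken at $h^0$.

Suppose that $\epsilon/f$ does not tend to zero. By \eqref{q1}, \eqref{q2} and \eqref{tower}, $\epsilon/f\to1$ along a subsequence. The two vectors $g$ then have the same scaling limit, up to sign. By \eqref{onek}, this contradicts the orthogonality of the two eigenfunctions of $S$. Hence $\xi_\parallel\sim1/f$.

For the profile let $n=\lceil x\xi_\perp\rceil$. By \eqref{gram}, the matrix $(\fa_z^*\Omega,\sigma_n\fa_y^*\Omega)$ is $O(e^{-c|z-y|})$, uniformly in $n$. We have $\sigma_n\fa_y^*=\pm\fa_y^*\sigma_n+O(e^{-c|y-n|})$, with the plus sign for $y<n$. Moreover
\[
(\fa_z^*\Omega,\fa_y^*\sigma_n\Omega)=\one_{z=y}(\Omega,\sigma_n\Omega)-(\fa_y\Omega,\fa_z\sigma_n\Omega)=m\one_{z=y}+o(1)
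\]
as $y,n\to\infty$. By Proposition \ref{quant}, the mass of $g$ on intervals of bounded length tends to zero. So \eqref{onek} gives
\[
\langle\sigma_{0,n}\rangle_h=m\sum_{y<n}g(y)^2-m\sum_{y\ge n}g(y)^2+o(1),
\]
and Proposition \ref{quant} identifies the limit. $\Box$

\app{11}{PROOF of THEOREM \ref{weak}.}

Let $L=b^{-1/(p-q)}$, so that $bz^{1-q}\le z^{1-p}+L^{1-p}$. For small $\delta$, the sequence $\omega=Cz^{-\delta}(z^{1-p}+bz^{1-q})$ is a weight for $h$. By Theorem \ref{red}, as quadratic forms,
\begin{equation}\label{wf}
F_h(f)=D+f-L^{1-p}\mathcal V(z/L)+O(\omega+f^2).
\end{equation}
Testing $F_h(f)\ge0$ on $G(z/L)$, with $G\in C_c^\infty(0,\infty)$, gives $\liminf L^{p-1}f\ge E>0$.

For the upper bound take $g\in\ker F_h(f)$, normalized by $\|g\|_\cE^2+L^{1-p}\|g\|^2=1$. Then $\sum_{z>n}\omega g^2\le Cn^{-\delta}$. So any pointwise limit of $g$ lies in $\cE$ and is annihilated by $F_{h^0}$. By Proposition \ref{energy} it is zero. Hence $g\to0$ pointwise, $\sum\omega g^2\to0$, and \eqref{wf} gives
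\begin{equation}\label{wf2}
(1+o(1))f\|g\|^2=L^{1-p}\sum\mathcal V(z/L)g^2-(g,Dg)+o(1).
\end{equation}
By \eqref{hardy}, $(g,Dg)-\frac{2ma}{p-1}\sum z^{1-p}g^2\ge c\|g\|_\cE^2-o(1)$. Combining this with \eqref{wf2}, the lower bound on $f$ and H\"older's inequality, we get
\begin{equation}\label{wf3}
c\le b\sum z^{1-q}g^2\le\big(L^{1-p}\|g\|^2\big)^{(p-q)/(p-1)}.
\end{equation}
If $p<3$, dropping $(g,Dg)$ in \eqref{wf2} now gives $\limsup L^{p-1}f\le\max\mathcal V$.

If $p=3$, then $L^2f$ is bounded, and the linear interpolations of $L^{-1/2}g(Lx)$ are bounded in $H_0^1$. Pass to a subsequence with limit $E'$ and weak limit $G$, respectively. Since $1<q<3$, the middle term of \eqref{wf3} tends to $\int x^{1-q}G^2$. So $G\neq0$. Testing the equation as in Appendix $A.8$ gives $G''/(2\kappa)+\mathcal VG=E'G$. Hence $E'\le E$. $\Box$

\begin{thebibliography}{99}

\bibitem{A} Abraham, D.B. Solvable model with a roughening transition for a planar Ising ferromagnet. Phys. Rev. Lett. \textbf{44}, 1165 (1980).

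\bibitem{ABP} Albano, E.V.; Binder, K.; Paul, W. Monte Carlo studies of $d=2$ Ising strips with long-range boundary fields. J. Phys.: Condens. Matter \textbf{12}, 2701 (2000).

\bibitem{BFS} Bach, V.; Fr\"ohlich, J.; Sigal, I.M. Renormalization group analysis of spectral problems in quantum field theory. Adv. Math. \textbf{137}, 205--298 (1998).

\bibitem{BM} Bissacot, R.; Maia, J. Phase transitions in the semi-infinite Ising model with a decaying field. arXiv:2311.18058.

\bibitem{CMT} Caputo, P.; Martinelli, F.; Toninelli, F.L. Multi-level pinning problems for random walks and self-avoiding lattice paths. arXiv:1410.2694.

\bibitem{CDH} Collet, P.; Dunlop, F.; Huillet, T. Wetting transitions for a random line in long-range potential. arXiv:1411.5130.

\bibitem{DG} Derezi\'nski, J.; G\'erard, C. Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians. Rev. Math. Phys. \textbf{11}, 383--450 (1999).

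\bibitem{DMBD} Drzewi\'nski, A.; Macio{\l}ek, A.; Barasi\'nski, A.; Dietrich, S. Interplay of complete wetting, critical adsorption, and capillary condensation. arXiv:0808.2966.

\bibitem{DRT} Duminil-Copin, H.; Raoufi, A.; Tassion, V. Sharp phase transition for the random-cluster and Potts models via decision trees. Ann. of Math. \textbf{189}, 75--99 (2019).

\bibitem{Fo} F\"ollmer, H. On the global Markov property. In \textsl{Quantum Fields -- Algebras, Processes}, 293--302. Springer, 1980.

\bibitem{FP} Fr\"ohlich, J.; Pfister, C.-E. Semi-infinite Ising model. II. The wetting and layering transitions. Comm. Math. Phys. \textbf{112}, 51--74 (1987).

\bibitem{G} Goldstein, S. Remarks on the global Markov property. Comm. Math. Phys. \textbf{74}, 223--234 (1980).

\bibitem{IOSV} Ioffe, D.; Ott, S.; Shlosman, S.; Velenik, Y. Critical prewetting in the 2d Ising model. arXiv:2011.11997.

\bibitem{KC} Kadanoff, L.P.; Ceva, H. Determination of an operator algebra for the two-dimensional Ising model. Phys. Rev. B \textbf{3}, 3918--3939 (1971).

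\bibitem{KS} Klaus, M.; Simon, B. Coupling constant thresholds in nonrelativistic quantum mechanics. I. Short-range two-body case. Ann. Physics \textbf{130}, 251--281 (1980).

\bibitem{KL} Kroll, D.M.; Lipowsky, R. Universality classes for the critical wetting transition in two dimensions. Phys. Rev. B \textbf{28}, 5273--5280 (1983).

\bibitem{LF} Lipowsky, R.; Fisher, M.E. Scaling regimes and functional renormalization for wetting transitions. Phys. Rev. B \textbf{36}, 2126--2141 (1987).

\bibitem{LN} Lipowsky, R.; Nieuwenhuizen, Th.M. Intermediate fluctuation regime for wetting transitions in two dimensions. J. Phys. A \textbf{21}, L89--L94 (1988).

\bibitem{MPW} Montroll, E.W.; Potts, R.B.; Ward, J.C. Correlations and spontaneous magnetization of the two-dimensional Ising model. J. Math. Phys. \textbf{4}, 308--322 (1963).

\bibitem{PS} Privman, V.; \v Svraki\'c, N.M. Wetting phenomena with long-range forces: exact results for the solid-on-solid model with the $1/r$ substrate potential. Phys. Rev. B \textbf{37}, 5974--5977 (1988).

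\bibitem{SML} Schultz, T.D.; Mattis, D.C.; Lieb, E.H. Two-dimensional Ising model as a soluble problem of many fermions. Rev. Mod. Phys. \textbf{36}, 856--871 (1964).

\end{thebibliography}
\end{document}
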